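\documentclass[a4paper,10pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\title{On periods of tilings of the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{tw}{\sc Theorem}[section]
\newtheorem{lemat}[tw]{\sc Lemma}
\newtheorem{wn}[tw]{\sc Corollary}
\newtheorem{ex}[tw]{\sc Example}
\newtheorem{uwi}[tw]{\sc Remarks}
\def\zet{\mathbb{Z}}
\def\proof{\noindent\textit{Proof.\,\,\,}}
\def\koniec{\hfill$\square$\medskip}

\begin{document}
\maketitle

\begin{abstract}
A tiling of $\zet$ is a partition of $\zet$ into translates $A+b$, $b\in B$, of a finite set $A$. The set $B$ is always periodic. The question of how large its least period $M$ can be in terms of the diameter $D$ of $A$ goes back to Newman (1977). Bir\'o proved that $M\leq \exp(D^{1/3+\varepsilon})$. In the present paper we show that $1/3$ can be replaced by $0$; more precisely, $M\leq\exp(D^{(\log 4+o(1))/\log\log D})$. We also consider tilings in which $M$ and $|A|$ have the same prime factors, for which \L aba and Zakharov placed the largest $M$ between $D^{3/2-\varepsilon}$ and $\exp(c(\log D)^2/\log\log D)$. We close this gap: the largest such $M$ is $\exp((1/4+o(1))(\log D)^2/\log\log D)$.
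\end{abstract}

\section{Introduction}

For sets $A,B$ in an abelian group we write $A\oplus B$ in place of $A+B$ if all sums $a+b$, $a\in A$, $b\in B$, are distinct. A finite set $A\subset\zet$ is a {\it tile} if $A\oplus B=\zet$ for some $B$, and the pair $(A,B)$ is then a {\it tiling}. Its {\it period} is the least positive integer $M$ with $B+M=B$. Let $\mathcal M(D)$ be the largest period of a tiling in which $\max A-\min A\leq D$.

In 1977, Newman \cite{N} showed that every tiling has a period and that $\mathcal M(D)\leq 2^D$. Kolountzakis \cite{K} and Ruzsa \cite{R} lowered this to $\exp(D^{1/2+o(1)})$, and in 2005 Bir\'o \cite{B} proved that
$$
\mathcal M(D)\leq \exp(D^{1/3+\varepsilon})
$$
for every $\varepsilon>0$ and all large $D$. This is the best general upper bound known to us. For tiles of a fixed cardinality Greenfeld and Tao \cite{GT} gave a bound which is polynomial in $D$, with an exponent growing with $|A|$. In the other direction, Kolountzakis \cite{K} found periods of order $D^2$, and in 2009 Steinberger \cite{St} obtained $\mathcal M(D)\geq\exp(c(\log D)^2/\log\log D)$. These results leave open whether $\mathcal M(D)$ grows like the exponential of a power of $D$. In this paper we prove that it does not (Theorem \ref{main}):

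\medskip
{\it Every tiling of $\zet$ by a tile of diameter at most $D$ has period at most}
$$
\exp\bigl(D^{(\log 4+o(1))/\log\log D}\bigr).
$$

Every tile admits a tiling whose period has the same prime factors as $|A|$ (see \cite{CM}), and the theory of tilings of $\zet$ is mostly concerned with such tilings. Let $\mathcal M_0(D)$ be the largest period of a tiling of this kind by a tile of diameter at most $D$. \L aba and Zakharov \cite{LZ} proved that $\mathcal M_0(D)\leq\exp(c(\log D)^2/\log\log D)$, and constructed such tilings with period at least $D^{3/2-\varepsilon}$. We find the asymptotic behaviour of $\log\mathcal M_0(D)$ (Theorem \ref{sharp}):
$$
\log\mathcal M_0(D)=\Bigl(\frac14+o(1)\Bigr)\frac{(\log D)^2}{\log\log D}.
$$
For $\mathcal M(D)$ itself we do not obtain matching bounds; what remains open is described at the end of the paper.

The first proof has a parallel in the work of Kisielewicz and \L ysakowska \cite{KL} on Keller's conjecture. They cut a cube tiling into cylinders and use the fact that the two halves of a cylinder are equivalent codes, that is, two packings of one set. Keller's condition then severely limits the ways in which these packings can differ. We cut a tiling of $\zet$ in a similar way. The part of Keller's condition is played by the divisor condition of Sands \cite{Sa}, which we use in the form of Tijdeman's dilation theorem \cite{T}; see \cite{LL} for a systematic account of these two tools. The lower bound for $\mathcal M_0(D)$ is an adaptation of the column shifting of \cite{K,St}.

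In Section 2 we collect the basic notions and outline the proof. Section 3 deals with the prime factors of the period which do not divide $|A|$, and Section 4 with those which do. The two main theorems are deduced in Section 5.

\section{Basic notions}

Throughout the paper $(A,B)$ is a tiling with period $M$, and
$$
0\in A\subseteq\{0,1,\ldots,D\},\qquad N=|A|\geq2.
$$
(For $N=1$ we have $M=1$.) By $\omega$ we denote the number of distinct prime factors of $N$. Logarithms are natural unless a base is shown.

Let $\zet_K=\zet/K\zet$. We regard $B$ also as a subset of $\zet_M$. Then $A\oplus B=\zet_M$, so $N$ divides $M$ and $B$ has $M/N$ elements in $\zet_M$. We write
$$
M=M_0M_1,
$$
where every prime factor of $M_0$ divides $N$, and $M_1$ is coprime to $N$. Note that every prime factor of $N$ divides $M_0$.

The {\it type} $\tau(n)$ of an integer $n\neq0$ is the largest divisor of $n$ all of whose prime factors divide $N$. Clearly,
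\begin{equation}\label{typ}
\gcd(n,M_0)=\gcd(\tau(n),M_0).
\end{equation}
Let $T(A)=\{\tau(a):a\in A\setminus\{0\}\}$. For $m\in T(A)$ let $g_m$ be the greatest common divisor of all elements of $A\setminus\{0\}$ of type $m$. These objects depend on $A$ only.

Let $E$ be a finite set of integers. A set $C\subseteq\zet_K$ is an {\it $E$-code} if the residues $e+c$, $e\in E$, $c\in C$, are distinct. Following the terminology of \cite{KL}, we call two $E$-codes $C,C'$ {\it equivalent} if $E\oplus C=E\oplus C'$.

\subsection{Our approach}

We identify $\zet_M$ with $\zet_{M_0}\times\zet_{M_1}$ and cut $B$ into {\it layers}
$$
B^y=\{c\in\zet_{M_0}:(c,y)\in B\},\qquad y\in\zet_{M_1}.
$$
Let $p^e$ be the exact power of a prime $p$ dividing $M_1$. Since $M/p$ is not a period of $B$, some two layers at distance $M/p$ are different. We show that they are nevertheless equivalent codes for each residue class of $A$ modulo $p^e$, just as the two halves of a cylinder in a cube tiling are. Therefore an element of one layer which is missing from the other must be covered by means of a non-zero element $a\in A$ divisible by $p^e$.

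This alone gives only $M_1\leq D^{N-1}$. The main point is that the divisibility by $p^e$ passes from $a$ to {\it every} element of $A$ of the same type. Thus one element of each type accounts for the whole of $M_1$, and there are only $D^{o(1)}$ types.

\begin{ex}
{\rm Let $A=\{0,p\}$, where $p$ is an odd prime, and let $\sigma\colon\zet_p\to\zet_2$ be a non-constant function. The set $B=\{n:n\equiv\sigma(n\bmod p)\pmod 2\}$ gives a tiling with $M_0=2$ and $M_1=p$. Its layers are $\{0\}$ and $\{1\}$, which are equivalent $A$-codes in $\zet_2$. Here $T(A)=\{1\}$ and $g_1=p$.}
\end{ex}

\subsection{Dilations}

The following lemma is due to Tijdeman \cite{T}. We recall the short proof from \cite{CM}.

\begin{lemat}\label{dil}
If $t$ is a positive integer coprime to $N$, then $tA\oplus B=\zet$.
\end{lemat}
\proof The set $tA$ again has $N$ elements, so by induction we may assume that $t$ is a prime. We have $1_A*1_B=1$, and the $t$-fold convolution power of $1_A$ is congruent to $1_{tA}$ modulo $t$. Hence
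$$
1_{tA}*1_B\equiv N^{t-1}\equiv 1\pmod t.
$$
The function on the left is therefore at least $1$ everywhere. It is periodic and has mean value $1$, so it equals $1$ everywhere.
\koniec

Since $B+M=B$, it follows that for such $t$ and for $a,a'\in A$, $b,b'\in B$,
\begin{equation}\label{keller}
ta+b\equiv ta'+b'\pmod M\quad\Longrightarrow\quad a=a'.
\end{equation}

We also use two standard facts about $\zet_K$. The congruence $ux\equiv v\pmod K$ has a solution $x$ if $\gcd(u,K)$ divides $v$. It has a solution coprime to $K$ if $\gcd(u,K)=\gcd(v,K)$. Both are immediate when $K$ is a prime power, and follow in general from the Chinese remainder theorem.

\section{Layers and equivalent codes}

In this section we estimate $M_1$. The first lemma is well known (compare \cite{CM}).

\begin{lemat}\label{layer}
For every $y\in\zet_{M_1}$ we have $A\oplus B^y=\zet_{M_0}$. In particular, all layers have $M_0/N$ elements.
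\end{lemat}
\proof Take a positive integer $t$ with $t\equiv1\pmod{M_0}$ and $t\equiv0\pmod{M_1}$. It is coprime to $N$, and $ta=(a,0)$ in $\zet_{M_0}\times\zet_{M_1}$ for every $a\in A$. By Lemma \ref{dil}, every point $(z,y)$ has exactly one representation $(a,0)+(c,y)$ with $a\in A$ and $c\in B^y$.
\koniec

Until Theorem \ref{new}, let $p$ be a prime factor of $M_1$, and let $p^e$ be the largest power of $p$ dividing $M_1$. We call the layers $B^y$ and $B^{y'}$ {\it $p$-neighbours} if $y-y'$ is a multiple of $M_1/p$.

\begin{lemat}\label{dich}
Let $B^y$ and $B^{y'}$ be $p$-neighbours, and let $c\in B^y$, $c'\in B^{y'}$. If $a,a'\in A$ satisfy
$$
\gcd(a-a',M_0)=\gcd(c-c',M_0),
$$
then $a\equiv a'\pmod{p^e}$.
\end{lemat}
\proof Assume on the contrary that $p^e$ does not divide $a-a'$. Then $a\neq a'$, and $\gcd(a-a',M_1)$ divides $M_1/p$, which in turn divides $y'-y$. Hence there is $t_1$ such that
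$$
t_1(a-a')\equiv y'-y\pmod{M_1}.
$$
By the assumption on the greatest common divisors, there is $t_0$ coprime to $M_0$ such that
$$
t_0(a-a')\equiv c'-c\pmod{M_0}.
$$
Let $t$ be a positive integer with $t\equiv t_0\pmod{M_0}$ and $t\equiv t_1\pmod{M_1}$. Every prime factor of $N$ divides $M_0$, so $t$ is coprime to $N$, whatever $t_1$ is. In $\zet_M$ we have
$$
ta+(c,y)=ta'+(c',y'),
$$
which contradicts (\ref{keller}).
\koniec

For an integer $j$ let $A^j=\{a\in A:a\equiv j\pmod{p^e}\}$. The next statement is the counterpart of the cylinder property in \cite[Section 3.1]{KL}.

\begin{wn}\label{cyl}
If $B^y$ and $B^{y'}$ are $p$-neighbours, then they are equivalent $A^j$-codes for every $j$.
\end{wn}
\proof By Lemma \ref{layer}, both layers are $A^j$-codes, and every $z\in\zet_{M_0}$ has unique representations $z=a+c=a'+c'$ with $a,a'\in A$, $c\in B^y$ and $c'\in B^{y'}$. Here $a-a'\equiv c'-c\pmod{M_0}$, so $a\equiv a'\pmod{p^e}$ by Lemma \ref{dich}. Thus $z\in A^j+B^y$ if and only if $z\in A^j+B^{y'}$.
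\koniec

\begin{tw}\label{new}
The number $M_1$ divides ${\rm lcm}\{g_m:m\in T(A)\}$. In particular,
$$
M_1\leq D^{|T(A)|}.
$$
\end{tw}
\proof Let $p$ and $e$ be as above. The number $M/p$ is divisible by $M_0$ and by $M_1/p$, and it is not a period of $B$. Therefore there are $p$-neighbours $B^y\neq B^{y'}$. They have the same cardinality, so we can choose $c\in B^y\setminus B^{y'}$.

Since $0\in A^0$, we have $c\in A^0+B^y$. By Corollary \ref{cyl}, $c=a+c'$ in $\zet_{M_0}$ for some $a\in A^0$ and $c'\in B^{y'}$. We have $a\neq0$ because $c\notin B^{y'}$. Put $m=\tau(a)$.

Let now $a^*\in A\setminus\{0\}$ be any element of type $m$. By (\ref{typ}),
$$
\gcd(a^*,M_0)=\gcd(a,M_0)=\gcd(c-c',M_0).
$$
Lemma \ref{dich}, applied to the pair $a^*,0\in A$, shows that $p^e$ divides $a^*$. Hence $p^e$ divides $g_m$. This proves the first assertion, and the second follows from $g_m\leq D$.
\koniec

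\section{Primes dividing the cardinality of the tile}

\subsection{The upper bound}

Let $A(x)=\sum_{a\in A}x^a$ and $B(x)=\sum_{b\in B\cap[0,M)}x^b$. Since $A\oplus B=\zet_M$,
\begin{equation}\label{roots}
A(\zeta)B(\zeta)=0\qquad{\rm whenever}\quad\zeta^M=1,\ \zeta\neq1.
\end{equation}
By $\Phi_s$ we denote the $s$-th cyclotomic polynomial, and by $\varphi$ Euler's function.

Fix a prime factor $q$ of $N$ and write
$$
N=q^vN',\qquad M=q^eM',
$$
where $q$ divides neither $N'$ nor $M'$. Thus $1\leq v\leq e$. We now identify $\zet_M$ with $\zet_{q^e}\times\zet_{M'}$ and consider the {\it slices}
$$
B_y=\{z\in\zet_{M'}:(y,z)\in B\},\qquad y\in\zet_{q^e}.
$$
Unlike layers, slices need not tile. However, they are sparse. The argument below is the one behind the condition (T1) of \cite{CM}.

\begin{lemat}\label{sparse}
For every $y\in\zet_{q^e}$ we have $|B_y|\leq M'/N'$.
\end{lemat}
\proof For $0\leq k\leq e$ let $\beta_k(j)$ be the number of elements of $B\cap[0,M)$ congruent to $j$ modulo $q^k$, and let $\mu_k=\max_j\beta_k(j)$. Then $\mu_0=M/N$, $\mu_e=\max_y|B_y|$, and $\mu_k\leq\mu_{k-1}$ for $k\geq1$.

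Suppose that $k\geq 1$ and $\Phi_{q^k}(x)=\sum_{i=0}^{q-1}x^{iq^{k-1}}$ divides $B(x)$. Then it divides $\sum_{j=0}^{q^k-1}\beta_k(j)x^j$, with a quotient of degree less than $q^{k-1}$. Hence $\beta_k$ is constant on residue classes modulo $q^{k-1}$, and so $\mu_k=\mu_{k-1}/q$.

For every other $k\in\{1,\ldots,e\}$ the polynomial $\Phi_{q^k}$ divides $A(x)$, by (\ref{roots}). Since $\Phi_{q^k}(1)=q$ and $A(1)=N$, there are at most $v$ such $k$. Consequently $\mu_e\leq (M/N)/q^{e-v}=M'/N'$.
\koniec

We need the uncertainty principle of Donoho and Stark \cite{DS}: if a non-zero function $g\colon\zet_K\to\mathbb C$ has support of size $s$, then $\sum_zg(z)\eta^z\neq0$ for at least $K/s$ of the $K$-th roots of unity $\eta$.

\begin{lemat}\label{power}
We have $q^e\leq4D/N'$.
\end{lemat}
\proof Since $M/q$ is not a period of $B$, there are $y\equiv y'\pmod{q^{e-1}}$ with $B_y\neq B_{y'}$. By Lemma \ref{sparse}, the function $1_{B_y}-1_{B_{y'}}$ on $\zet_{M'}$ has support of size at most $2M'/N'$. For an $M'$-th root of unity $\eta$ let
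$$
f_\eta(u)=\sum_{z\in B_u}\eta^z,\qquad u\in\zet_{q^e}.
$$
By the uncertainty principle, $f_\eta(y)\neq f_\eta(y')$ for at least $N'/2$ values of $\eta$.

Fix such an $\eta$. The function $f_\eta$ is not $q^{e-1}$-periodic, so there is a primitive $q^e$-th root of unity $\xi$ with
$$
B(\xi\eta)=\sum_{u\in\zet_{q^e}}f_\eta(u)\xi^u\neq0.
$$
By (\ref{roots}), $A(\xi\eta)=0$. As $q^e$ and $M'$ are coprime, $\xi$ can be sent to any other primitive $q^e$-th root of unity $\xi'$ by a Galois automorphism which fixes $\eta$. Thus $A(\xi'\eta)=0$ for all such $\xi'$.

The products $\xi'\eta$ obtained in this way are distinct, and $A(x)$ is a non-zero polynomial of degree at most $D$. Hence $\varphi(q^e)N'/2\leq D$, and it remains to note that $\varphi(q^e)\geq q^e/2$.
\koniec

Multiplying the bounds of Lemma \ref{power} over all prime factors $q$ of $N$ we get the following.

\begin{wn}\label{old}
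For every tiling, $M_0\leq N(4D/N)^\omega$.\hfill$\square$
\end{wn}

\subsection{Shifting columns}

We now construct tilings with $M_1=1$ for which Corollary \ref{old} is nearly attained. As in \cite{K,St}, we start from a lattice tiling and shift disjoint columns, one in each direction. The lengths of the columns are built from the primes which already divide $|A|$.

\begin{lemat}\label{constr}
Let $r\geq2$, let $q_0=2<q_1<\cdots<q_r$ be primes, and let $N=q_0q_1\cdots q_r$. Let $k$ be the power of $2$ with $r\leq k<2r$. For $1\leq i<r$ let $w_i>1$ be a power of $q_{i+1}$, and let $w_r>1$ be a power of $q_1$. Then there is a tiling $(A,B)$ such that $|A|=N$, the diameter of $A$ is at most $3r^2N\max_iw_i$, and the period is $Nkw_1\cdots w_r$.
\end{lemat}
\proof Put $u_0=N/2$ and $u_i=kw_iN/q_i$ for $1\leq i\leq r$. Each $u_i$ is divisible by all primes $q_j$ with $j\neq i$, and not by $q_i$. Therefore
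$$
A=\Bigl\{\sum_{i=0}^rx_iu_i:\ x_i\in\{0,\ldots,q_i-1\}\Bigr\}
$$
is a complete system of residues modulo $N$, and $A\oplus N\zet=\zet$. The diameter of $A$ is at most $N/2+rkN\max_iw_i\leq3r^2N\max_iw_i$.

For $1\leq i\leq r$ consider the {\it column}
$$
C_i=iN+q_iu_i\zet=N(i+kw_i\zet).
$$
The columns are contained in $N\zet$. They are pairwise disjoint because $1,\ldots,r$ are distinct modulo $k$. We have $\{0,u_i,\ldots,(q_i-1)u_i\}+q_iu_i\zet=u_i\zet$, so the set $A\oplus C_i$ is invariant under the translation by $u_i$. In other words, $A\oplus C_i=A\oplus(C_i+u_i)$. It follows that
$$
B=\Bigl(N\zet\setminus\bigcup_{i=1}^rC_i\Bigr)\cup\bigcup_{i=1}^r(C_i+u_i)
$$
satisfies $A\oplus B=\zet$.

The numbers $0,u_1,\ldots,u_r$ are distinct modulo $N$. Since $w_i\geq3$, the relative density of $B$ in $N\zet$ is at least $1-r/(3k)\geq2/3$, while in every other residue class modulo $N$ it is at most $1/(3k)$. So if $B+t=B$, then $N$ divides $t$. The translation by $t$ then preserves $B\cap(u_i+N\zet)=C_i+u_i$, and hence $Nkw_i$ divides $t$ for every $i$. Conversely, every common multiple of the numbers $Nkw_i$ preserves $B$. The $w_i$ are pairwise coprime, so the period is $Nkw_1\cdots w_r$.
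\koniec

\section{Periods of tilings of $\zet$}

In this section $L=\log D$, and all terms $o(1)$ tend to $0$ as $D\to\infty$, uniformly over all tilings. From $\omega!\leq N\leq D+1$ we have
\begin{equation}\label{omega}
\omega(\log\omega-1)\leq\log N\qquad{\rm and}\qquad\omega\leq(1+o(1))\frac{L}{\log L}.
\end{equation}
Theorem \ref{new} and Corollary \ref{old} give, for every tiling,
\begin{equation}\label{both}
M\leq(4D)^\omega D^{|T(A)|}.
\end{equation}

\begin{tw}\label{main}
We have
$$
\mathcal M(D)\leq\exp\bigl(D^{(\log4+o(1))/\log\log D}\bigr).
$$
In particular, $\mathcal M(D)\leq\exp(D^\varepsilon)$ for every $\varepsilon>0$ and all sufficiently large $D$.
\end{tw}
\proof We estimate $|T(A)|$ by Rankin's method. Every type in $T(A)$ is a positive integer $m\leq D$ whose prime factors divide $N$. Hence, for every $\sigma>0$,
$$
|T(A)|\leq\sum_{m\in T(A)}(D/m)^\sigma\leq D^\sigma\prod_{q\mid N}(1-q^{-\sigma})^{-1}.
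$$
Take $\sigma=\log2/\log L$, and fix $\delta\in(0,1)$. There are at most $L^{1-\delta}$ primes $q<L^{1-\delta}$. For each of them the factor in the product is at most $(1-2^{-\sigma})^{-1}=O(\log L)$, so together they contribute $\exp(o(L/\log L))$. For every other prime $q$ we have $q^{-\sigma}\leq2^{-(1-\delta)}$. By (\ref{omega}),
$$
\log|T(A)|\leq\Bigl(\log2+\log\frac1{1-2^{-(1-\delta)}}+o(1)\Bigr)\frac L{\log L}.
$$
As $\delta$ is arbitrary, $\log|T(A)|\leq(\log4+o(1))L/\log L$. By (\ref{both}) and (\ref{omega}), $\log M\leq|T(A)|L+O(L^2)$, and the theorem follows.
\koniec

Each prime occurs in a type with one of at most $1+\log_2D$ exponents. Thus $|T(A)|\leq(1+\log_2D)^\omega$, and (\ref{both}) yields a quasi-polynomial bound when $\omega$ is bounded, however large the tile is.

\begin{wn}
If $|A|$ has at most $k$ distinct prime factors, then every tiling by $A$ has period at most $(4D)^kD^{(1+\log_2D)^k}$.\hfill$\square$
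\end{wn}

\begin{tw}\label{sharp}
We have
$$
\log\mathcal M_0(D)=\Bigl(\frac14+o(1)\Bigr)\frac{(\log D)^2}{\log\log D}.
$$
Moreover, the upper bound holds for $\log M_0$ in an arbitrary tiling by a tile of diameter at most $D$.
\end{tw}
\proof By Corollary \ref{old},
$$
\log M_0\leq\log N+\omega\log(4D/N).
$$
If $\omega\leq L/(\log L)^2$, then the right-hand side is $o(L^2/\log L)$. Otherwise $\log\omega-1\geq(1-o(1))\log L$, and (\ref{omega}) gives $\omega\leq(1+o(1))\log N/\log L$. Since $\log N\cdot\log(4D/N)\leq(\log4D)^2/4$, we obtain
$$
\log M_0\leq\Bigl(\frac14+o(1)\Bigr)\frac{L^2}{\log L}.
$$

For the lower bound let $q_0<q_1<\cdots$ be the sequence of all primes, and let $r$ be the largest integer with $N=q_0\cdots q_r\leq\sqrt D$. By the prime number theorem,
$$
\log N=\Bigl(\frac12+o(1)\Bigr)L,\qquad r=\Bigl(\frac12+o(1)\Bigr)\frac L{\log L},\qquad q_r=O(L).
$$
Let $W=D/(3r^2N)$. In Lemma \ref{constr} take as $w_i$ the largest power of the prescribed prime which does not exceed $W$. Then $w_i>W/q_r$, so $\log w_i=(1/2+o(1))L$ uniformly in $i$; in particular, $w_i>1$ for large $D$. The resulting tile has diameter at most $D$. The period $M$ has the same prime factors as $N$, and
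$$
\log M\geq\sum_{i=1}^r\log w_i=\Bigl(\frac14+o(1)\Bigr)\frac{L^2}{\log L}.
$$
\koniec

\begin{uwi}
{\rm The exact order of $\mathcal M(D)$ is not determined here. Our results give
$$
\Bigl(\frac14+o(1)\Bigr)\frac{(\log D)^2}{\log\log D}\ \leq\ \log\mathcal M(D)\ \leq\ D^{(\log4+o(1))/\log\log D},
$$
and by Theorem \ref{sharp} the whole gap is due to the factor $M_1$. In Theorem \ref{new} we pay a factor $D$ for every type, whereas the construction in Lemma \ref{constr} uses fewer than $\omega$ columns. If $O(\omega)$ of the numbers $g_m$ always sufficed to account for $M_1$, then Steinberger's lower bound for $\log\mathcal M(D)$ would be of the right order. We do not know whether this is so.}
\end{uwi}

\end{document}
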